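# Sprinkling by switchings: Hamilton cycles in the random d-process and in random graphs of minimum degree three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the final graph of the random $d$-process is Hamiltonian with high probability for every $d\ge3$. This is the graph obtained by iterating the La–Kabkab bilateral agreement rule until no further edge can be formed. We also prove the conjecture that a uniform random graph with $cn$ edges and minimum degree at least three is Hamiltonian with high probability for every $c\ge 3/2$. This was known for $c\ge2.66\ldots$. Both results follow from one theorem about random graphs whose law changes by a bounded factor under a switching.

## 1. Introduction

"Whp" means with probability tending to one as $n\to\infty$.

### Iterated bilateral agreement

In the La–Kabkab model the edges of $K_n$ have i.i.d. continuous costs. Each vertex names its cheapest edges, up to its budget, and an edge is formed if both ends name it. Moharrami, Subramanian, Liu and Sundaresan [1] found the local limit. They asked what the limit says about global structure, and what the limit becomes if vertices iterate the rule to use up their budgets (open problems 3 and 5 there).

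Let all budgets equal $d$. Call a pair *available* if it is not yet an edge and both its ends have degree less than $d$. In each round, a vertex of degree $d-k$ names its $k$ cheapest available pairs. The end result is the graph $G^*$ obtained by always adding the cheapest available pair.

Indeed, suppose that all edges formed so far lie in $G^*$. If $e\notin G^*$, then one end of $e$ has $d$ cheaper edges in $G^*$. Those not yet formed are available, so that end does not name $e$. Also, each round forms the cheapest available pair, so all of $G^*$ is eventually formed.

Thus iterated agreement produces the final graph of the *random $d$-process*, which repeatedly adds a uniformly random available pair. The following is known about this process.

- Its local limit [2] and its giant component transition [3] have been determined.
- For $dn$ even, the final graph is whp $d$-regular [4]. It is whp connected if $d\ge3$ [5].
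- Hamiltonicity was analysed for $d=2$ in [6].
- Wormald [7, Conjecture 6.3] conjectured contiguity with the uniform regular graph. By Robinson and Wormald [8], this would imply Hamiltonicity for $d\ge3$. Harangi and Márton [9] recently disproved contiguity for all $d\ge31$.

To my knowledge, Hamiltonicity was not known for any $d\ge3$.

**Theorem 1.** Fix $d\ge3$ and let $dn$ be even. The final graph of the random $d$-process is whp Hamiltonian.

### Minimum degree three

Let $G^{(k)}_{n,m}$ be uniform among graphs on $[n]$ with $m$ edges and minimum degree at least $k$. It is conjectured that $G^{(3)}_{n,cn}$ is whp Hamiltonian for all $c\ge3/2$; see [10] and [11, §2.3]. This was proved for $c\ge64$ [12], then for $c\ge10$ [13], and then for $c\ge 2.66\ldots$ [14].

The $k$-core of the random graph process is whp Hamiltonian as soon as it appears for $k\ge15$ [15], and in fact for $k\ge4$ [16]. For given degree sequences of minimum degree at least four, Johansson [17] reduced Hamiltonicity to a condition of 2-factor type.

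For an integer random variable $D$ with mean $\mu$, put
$$h(s)=\mathbb E\min\{2,\mathrm{Bin}(D,s)\},\qquad \Phi(s)=\max_{t\in[0,1]}\{h(s)+h(t)-\mu st\}.$$

**Theorem 2.** Fix $k\ge 3$.

1. If $kn/2\le m=O(n)$, then $G^{(k)}_{n,m}$ is whp Hamiltonian.
2. If $m=O(n)$, then whp the $k$-core of $G_{n,m}$ is empty or Hamiltonian.
3. The uniform graph with any prescribed degrees in $\{3,\dots,7\}$, of even sum, is whp Hamiltonian.
4. Consider the uniform graph with prescribed degrees $d_v\ge3$, where $\sum_v e^{d_v}=O(n)$ and the degree distribution converges to that of $D$. If $\Phi>2$ on $(0,1)$, it is whp Hamiltonian. If $\Phi(s)<2$ for some $s$, it whp has no 2-factor.

Part 2 concerns any deterministic $m=m(n)$. We do not prove the hitting-time version for $k=3$.

### The general theorem

*Switching* the oriented edges $(u,v)$ and $(u',v')$ replaces $uv,u'v'$ by $uu',vv'$. A *2-matching* is an edge set of maximum degree at most two. Let $\operatorname{def}(H)$ be $n$ minus the largest size of a 2-matching of $H$.

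For each $n$, fix degrees $d_v\ge3$ and a forest $\Lambda$ on $[n]$. Its components, including singletons, are called *blocks*. Let $G$ be a random simple graph that has these degrees and contains $\Lambda$. Edges outside $\Lambda$ are *free*. Let $G_q$ be obtained from $G$ by deleting each edge independently with probability $q$.

**Theorem 3.** Suppose that the following hold for a constant $K$.

- **(A1)** Either (a) $\Lambda$ has no edges and $\sum_v e^{d_v}\le Kn$; or (b) all $d_v\le K$, and the blocks satisfy $\sum_B|B|^2\le Kn$ and $\max_B|B|=n^{o(1)}$.
- **(A2)** $\mathbb P(G=G')\le K\,\mathbb P(G=G'')$ whenever the simple graphs $G',G''$ differ by a switching of free edges.
- **(A3)** $\limsup_n \mathbb E\operatorname{def}(G_q)/n=o(q)$ as $q\to0$.

Then $G$ is whp Hamiltonian. If $G$ is $d$-regular with $d$ fixed, then (A3) follows from (A1) and (A2).

The main idea is Lemma 5. It gives us a linear number of random, optional switchings, at the price of deleting a well-separated random set of edges. We use these switchings to build a 2-factor, to modify it until every cycle carries many of them, and finally to merge the cycles.

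Lemma 5 is in the spirit of McDiarmid's coupling [19] and the Aizenman–Grimmett inequality [20]. The proof also borrows boosters from Pósa's method, closures of the kind used by Shelah and Spencer, and the counting of execution records from Moser and Tardos. Section 5 rests on Salez's formula for 2-matchings [18].

## 2. Sprinkling

In Sections 2–4, the constants $C,c>0$ depend only on $K$ and may change from line to line. We fix $\ell=200$ and a sufficiently small $\varepsilon>0$. We write $o_\varepsilon(1)$ for a quantity that tends to zero when first $n\to\infty$ and then $\varepsilon\to0$.

The number $M$ of free edges is deterministic and satisfies $n/2\le M\le Cn$. The distance between two edges is the least distance between their ends.

Given $G$, we make two independent kinds of random choices.

- **Marks** are independent uniform free edges, drawn in pairs. Let $R$ be the set of marks at distance greater than $\ell$ from all marks of earlier pairs. A free edge is *clear* if it is at distance greater than $\ell$ from every mark.
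- **Options** are the consecutive pairs in a uniformly random sequence of distinct, randomly oriented free edges. An option is *valid* if both its edges are clear. To *perform* an option is to switch its two edges.

### First moments

Given at most $\varepsilon n$ options, form $G^\sharp$ as follows. For each option, delete its two edges and join their ends to a new vertex. The new vertex is a *hub* and its edges are *spokes*. With no options, $G^\sharp=G$.

Put $d_v=4$ for hubs and $\operatorname{vol}(S)=\sum_{v\in S}d_v$. Treat hubs as singleton blocks. Let $\Gamma$ be the multigraph obtained from $G^\sharp$ by contracting the edges of $\Lambda$. By (A1),
$$\sum_B\operatorname{vol}(B)^2\le Cn,\qquad \sigma:=\max_B\operatorname{vol}(B)=n^{o(1)}.$$
A *core* is a possibly empty subgraph of minimum degree at least two. Its *excess* is $x(J)=e(J)-v(J)$.

**Lemma 4.**

1. Let $1\le s\le n/20$ and $-1\le x\le s$. Summing over the $s$-sets $S$ that span at least $s+x$ edges of $G^\sharp$,
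$$\mathbb E\sum_S e^{\operatorname{vol}(S)/2}\le C^s(s/n)^x.$$
Restricting to sets that contain a hub gains a factor $\varepsilon$.
2. Let $j\le n/10$. The expected number of cores of $\Gamma$ with $j$ edges, excess $x$ and at least $y$ hubs is at most $C^j\varepsilon^y(\sigma^2j/n)^x$.

*Proof.* We first show that every set $J$ of at most $n/10$ pairs outside $\Lambda$ satisfies
$$\mathbb P(J\subseteq G^\sharp)\le\prod_{uv\in J}\frac{Cd_ud_v}{n}.\tag{1}$$
Suppose $G\supseteq J'\cup\{uv\}$, where $uv\notin J'$ and $|J'|<n/10$. All degrees are $O(\log n)$. So we can switch $(u,v)$ with at least $n/2$ oriented free edges while keeping $J'$ and keeping the graph simple. Each resulting graph arises in at most $d_ud_v$ ways. By (A2) and induction, (1) holds for $G$.

For $G^\sharp$, specify for each spoke which of the four ends of the option it represents. Given $G$ and the previous choices, an oriented option edge has one prescribed end $u$ with probability at most $Cd_u/n$. It has two prescribed ends $u,v$ with probability at most $C/n$, and only if $uv\in G$. This proves (1).

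For part 1, at most $(2j)^j/\prod k_v!$ graphs on $S$ have degrees $k_v$ with sum $2j$. By (1), $S$ therefore spans at least $j$ edges outside $\Lambda$ with probability at most $(Cj/n)^je^{\operatorname{vol}(S)/2}$.

If $\Lambda[S]$ has $k$ components, we need $j=k+x$. The sum of $e^{\operatorname{vol}(S)}$ over such sets is at most $C^sn^k/k!$. To see this, choose a root in each component and then, in case (b), the $\Lambda$-neighbours that belong to $S$. Finally, $j^j/k!\le e^{2s}(2s)^x$. A hub is always a root and has at most $\varepsilon n$ choices.

For part 2, put $k=j-x$. Choose blocks $B_1,\dots,B_k$ and degrees $k_i\ge2$ with sum $2j$, the latter in at most $4^j$ ways. Then choose an endpoint in its block for each half-edge, and pair the half-edges. Since $\sum_B\operatorname{vol}(B)^{k_i}\le Cn\sigma^{k_i-2}$, (1) bounds the expectation by
$$4^j(Cn)^k\sigma^{2x}(2j)^j(C/n)^j/k!\le C^j(\sigma^2j/n)^x.$$
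Requiring $y$ hubs gives a further factor of at most $2^k\varepsilon^y$. ∎

Part 1 has three consequences that we use below.

- The expected number of pairs of edges of $G$ within distance $\ell$ is $O(n)$.
- The expected number of edges of $G$ within distance $\ell$ of a cycle of length at most $\ell$ is $O(1)$.
- For every $\eta>0$ there is $\delta'>0$, independent of $\varepsilon$, such that whp
$$e_{G^\sharp}(S)\le(1+\eta)|S|\quad\text{whenever }|S|\le\delta'n.\tag{2}$$

### Trading options for deletions

Draw $i$ options and $j$ pairs of marks. Say that we *win* if performing some set of valid options makes $G-R$ a Hamiltonian multigraph. Let $\pi(i,j)$ be the probability of winning. Adding an option cannot destroy a win, and adding marks cannot create one.

**Lemma 5.** Put $\kappa=1/(2K+1)$, $r=\lfloor\varepsilon n\rfloor$ and $t=\lfloor\kappa r/6\rfloor$. Then
$$\mathbb P(G\text{ is Hamiltonian})\ge\pi(3t,r)-C\varepsilon-o(1).$$

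*Proof.* We claim that, for $i<r$,
$$\pi(i+1,j)-\pi(i,j)\le2K\big(\pi(i,j)-\pi(i,j+1)\big)+C/n.\tag{3}$$
Let $\omega$ consist of $G$, the $i$ options and the $j$ pairs of marks. The left side of (3) is the probability that $\omega$ loses but wins with one more option $(e,f)$. In that event, $e=(u,v)$ and $f=(u',v')$ are clear. At a cost of $C/n$, we may assume that they are at distance at least two.

Switch them, obtaining a simple graph $G'$ with new edges $e'=(u,u')$ and $f'=(v,v')$. Let $\omega'$ consist of $G'$ with the same marks and the same $i$ options. The balls of radius $\ell$ around the marks have not changed. So $R$ and the set of valid options have not changed, and $e',f'$ are clear.

Now $\omega'$ wins, because the win above had to use $(e,f)$. However, $\omega'$ loses if $(e',f')$ is added as a further pair of marks. Indeed, both edges are then deleted, $G'-R-e'-f'\subseteq G-R$, and no option becomes valid.

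The map $(\omega,e,f)\mapsto(\omega',e',f')$ is injective. Orient the extra marks at random. The two outcomes then have probabilities
$$\frac{\mathbb P(\omega)}{4(M-2i)(M-2i-1)}\quad\text{and}\quad\frac{\mathbb P(\omega')}{4M^2}.$$
By (A2), the first is at most $2K$ times the second. This proves (3).

Rewrite (3) as
$$\kappa\pi(i+1,j)+(1-\kappa)\pi(i,j+1)\le\pi(i,j)+C/n.$$
Iterating $r$ times gives $\pi(0,0)\ge\mathbb E\,\pi(W,r-W)-C\varepsilon$, where $W\sim\mathrm{Bin}(r,\kappa)$. Whp $W\ge3t$, and monotonicity finishes the proof. ∎

It remains to show that $\pi(3t,r)=1-o_\varepsilon(1)$.

### The typical situation

Split the options into three batches of size $t$. From now on, $G^\sharp$ and $\Gamma$ are built from batches 1 and 2. A *version* is a graph obtained from $G$ by performing some valid options of these two batches. An edge is *good* if it is a clear edge of $G$ that belongs to neither batch. Good edges lie in $\Gamma$ and in every version.

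**Lemma 6.** There are $\delta,c_0>0$, depending only on $K$, with the following property. Fix any $\theta\in(0,1/10]$ and put $N=n^{1-\theta}$. With probability $1-o_\varepsilon(1)$, all of the following hold.

- **(S1)** Every hub has degree four. Every version is simple, and in it each set $S$ of at most $\delta n$ vertices spans at most $(1+\frac1{2\ell})|S|$ edges.
- **(S2)** In every version, the edges of $R$ are at distance greater than $\ell$ from each other and from all cycles of length at most $\ell$.
- **(S3)** At most $\sqrt\varepsilon\,n$ free edges of $G$ are not good.
- **(S4)** $\Gamma$ has at most $\sqrt n$ cycles of length at most $c_0\log n$.
- **(S5)** Every core $J\subseteq\Gamma$ with $e(J)\le N$ has $x(J)\le Ce(J)/(\theta\log n)$.
- **(S6)** In every such core, and in every cycle of $\Gamma$, at least half of the edges are good.

*Proof.* By Lemma 4, with probability $1-O(\varepsilon)$ the two edges of each option are vertex-disjoint and no cycle of length at most $2\ell$ in $G^\sharp$ contains a hub. Then all versions are simple, and their cycles of length at most $\ell$ are cycles of $G$.

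Suppose that $S$ spans more than $(1+\eta)|S|$ edges in a version, where $\eta=1/(2\ell)$. Take $\lfloor(1+\eta)|S|\rfloor+1$ of them, and replace each one that comes from an option by its two spokes. This gives a subgraph of $G^\sharp$ with at most $4|S|$ vertices and excess greater than $\eta|S|$. So (2) implies (S1).

Valid options do not change the balls of radius $\ell$ around marks. Hence (S2) and (S3) follow from the first two consequences of Lemma 4 and Markov's inequality.

Properties (S4) and (S5) follow by summing the bound of Lemma 4(2). Here we use that $\sigma^2j/n\le n^{-\theta/2}$ for $j\le N$.

For (S6), property (S3) deals with cycles longer than $cn$, for any fixed $c$. Consider the other cores in (S6), and let $j$ be the number of edges. The expected number of them with more than $j/4$ spokes is at most $\sum_jC^j\varepsilon^{j/16}=o_\varepsilon(1)$. It remains to exclude a core $J$ with more than $j/4$ edges of $G$ that are not clear.

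In case (b), at least $j/C$ of these edges have disjoint neighbourhoods of bounded size, each containing a mark. For a given $J$ this has probability at most $2^j(C\varepsilon)^{j/C}$. Lemma 4(2) finishes this case.

In case (a) we have $\Gamma=G^\sharp$. Join each of these edges to an end of a mark by a path of length at most $2\ell$. Together with $J$, these paths form a graph with a vertex set $S$ of size $s\le(2\ell+1)j$ and with at least $s$ edges. Let $J'$ be its largest core.

Apply (2) with $\eta$ small in terms of $\ell$. The degrees greater than two in $J'$ sum to at most $6x(J')\le6\eta s$. So at least $j/8$ of our edges are at distance greater than $4\ell$ in $J'$ from all vertices of degree greater than two. Two edges joined to the same vertex are within distance $4\ell$ in $J'$. Each end of a mark therefore serves at most $8\ell+3$ of these $j/8$ edges. It follows that $S$ meets at least $s/C$ marks.

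Given $G$ and the options, a set $S$ meets at least $k$ marks with probability at most
$$(4\varepsilon\operatorname{vol}S)^k/k!\le(8\varepsilon)^ke^{\operatorname{vol}(S)/2}.$$
By Lemma 4(1), the total probability is at most $\sum_{s\ge1}C^s(8\varepsilon)^{s/C}=o_\varepsilon(1)$. ∎

Call this event $\mathcal S$. It does not depend on batch 3.

On $\mathcal S$, each cycle of a version has a *trace* in $\Gamma$. To obtain it, contract the edges of $\Lambda$ and replace each old or new option edge by its two spokes. The trace is nonempty and has even degrees, so it contains a cycle of $\Gamma$. Its good edges belong to the original cycle, and disjoint cycles have edge-disjoint traces. Likewise, a path of length $k$ in a version gives a walk of length at most $2k$ in $\Gamma$.

## 3. Three deterministic lemmas

For a connected vertex set $S$ of a graph $H$, put $z(S)=e_H(S)-|S|+1$. Let $\lambda(S)$ count the vertices of $S$ that have degree two in $H$. Call a simple graph $H$ on $[n]$ *admissible* if it has minimum degree at least two and
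$$\lambda(S)+2z(S)\le\max\{2,|S|/20\}\quad\text{for all connected $S$ with }|S|\le\delta n.$$

**Lemma 7.** Assume $\mathcal S$. Let $G'$ be a version, and let $X$ be a set of good edges at pairwise distance greater than $2\ell$ in $\Gamma$. Suppose that $X=\emptyset$ or that $G'-X$ has no cycle of length at most $\ell$. Then $H=G'-R-X$ is admissible.

*Proof.* The deleted edges are at pairwise distance greater than $\ell$ in $G'$. So $H$ has minimum degree at least two.

If $|S|\le\ell$, then $S$ meets at most one deleted edge, so $\lambda\le2$. Also $z\le1$ by (S1). By (S2) and the hypothesis, $\lambda$ and $z$ are not both positive.

If $|S|>\ell$, pick an end in $S$ of each deleted edge that meets $S$. The balls of radius $\ell/2$ around these vertices in $H[S]$ are disjoint, so $\lambda\le4|S|/\ell$. By (S1), $2z\le3|S|/\ell$. Since $\ell=200$, this suffices. ∎

An *improvement* of a 2-matching $F$ is a larger 2-matching that differs from it in at most $C\log n$ edges. A *booster* is an ordered pair of distinct oriented edges whose switching makes an improvement possible. Put $\gamma=\delta^2/(3K)$.

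**Lemma 8.** Let $H$ be admissible, and let $F$ be a 2-matching of $H$ with $|F|<n$ that has no improvement in $H$. Let $Z$ be a set of at most $\gamma n$ edges that contains all edges at vertices of degree two. Then at least $(\gamma n)^2$ boosters have both edges outside $\Lambda\cup Z$.

*Proof.* Choose a root $w$ with $\deg_Fw\le1$. We grow a tree level by level, giving each vertex certain edges as *exits*.

The root has two exits, and every other vertex on an even level has one. These exits are edges outside $F$. An even vertex of degree two in $H$ gets one exit fewer. A vertex on an odd level has $F$-degree two, since otherwise flipping its path to the root would improve $F$. Its exits are its two $F$-edges.

An exit adds a new vertex to the tree unless its other end is already there. In the latter case it is *blocked*.

Let $S$ consist of levels $0,\dots,2k$, and suppose $|S|\le\delta n$. Let $y$ be the size of level $2k$. Let $\alpha$ and $\beta$ count the earlier even and odd vertices, and let $z_0$ and $z_1$ count their blocked exits. Let $\lambda_0$ of the earlier even vertices have degree two. Then
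$$\beta=\alpha+1-\lambda_0-z_0,\qquad \alpha+y-1=2\beta-z_1,\qquad z_0+z_1\le2z(S).$$
Hence $|S|\le3\alpha+4$, and
$$y=\alpha+3-2\lambda_0-2z_0-z_1\ge\alpha+3-2\big(\lambda(S)+2z(S)\big).$$
For $k=1$ we have $\alpha=1$, $z_0=0$ and $\lambda_0\le1$, so admissibility gives $y\ge2$. From then on $\alpha\ge3$, and admissibility gives $y\ge\alpha/2$. So within $O(\log n)$ levels the tree has more than $\delta n$ vertices.

By Cauchy–Schwarz, the tree meets at least $\delta^2n/K$ blocks. It therefore has at least $2\gamma n-1$ edges outside $\Lambda\cup Z$.

Take such an edge $e$, and let $u$ be its even end. Flipping the path from $w$ to $u$ gives a 2-matching $F'$ with $|F'|=|F|$, $e\notin F'$ and $\deg_{F'}u\le1$. Since $\sum_v(2-\deg_{F'}v)\ge2$, either some $w'\ne u$ has $\deg_{F'}w'\le1$, or $w'=u$ has $\deg_{F'}w'=0$.

Grow a second tree from $w'$, using $F'$. As $u$ has degree at least three in $H$, we can choose its exits to be different from $e$. The tree cannot reach $u$ on an odd level, since that would give an improvement. So the tree avoids $e$.

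This tree has at least $\gamma n$ edges $f\notin\Lambda\cup Z$ whose even end $u'$ is different from $u$. Flipping the path to $u'$ gives a 2-matching of size $|F|$ that avoids $e$ and $f$, and in which $u$ and $u'$ have degree at most one. Switching $e$ and $f$ so as to create $uu'$ allows us to add that edge. ∎

The next lemma will stop us from forming a cycle entirely out of edges that we have already examined. Put
$$L=\big\lceil\log n/\sqrt{\log\log n}\,\big\rceil.$$

**Lemma 9.** Assume $\mathcal S$. Let $\emptyset=Y_0\subseteq Y_1\subseteq\cdots$ be sets of good edges, each of size at most $2n^{1-2\theta}$. There are sets $X_0\subseteq X_1\subseteq\cdots$ of good edges, with $X_i$ determined by $Y_0,\dots,Y_i$, such that:

1. $|X_i|\le3|Y_i|+3L\sqrt n$;
2. the edges of $X_i$ are at pairwise distance greater than $2\ell$ in $\Gamma$;
3. every cycle of $\Gamma-X_i$ has at least $L$ good edges outside $Y_i$.

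*Proof.* For a core $A$, let $\operatorname{comp}(A)$ count its components and let $g_i(A)$ count its good edges outside $Y_i$. Put
$$\psi(A)=2x(A)+\operatorname{comp}(A),\qquad\phi_i(A)=L\psi(A)-g_i(A).$$
Start with $A_{-1}=\emptyset$. Let $A_i$ maximize $\phi_i$ among the cores that contain $A_{i-1}$ and have at most $N$ edges.

By induction, $\phi_i(A_i)\ge0$. By (S4) and (S5), and since $L=o(\log n)$, we have $L\psi(A_i)\le L\sqrt n+o(e(A_i))$. By (S6), $g_i(A_i)\ge e(A_i)/2-|Y_i|$. Hence
$$e(A_i)\le3|Y_i|+3L\sqrt n=o(N).\tag{4}$$

*Threads.* Let $A\subsetneq B$ be cores. Call a vertex of $B$ special if it lies in $A$ or has degree at least three in $B$. The edges of $B\setminus A$ split into *threads* of two kinds. There are $T$ paths, possibly closed, with special ends and no special interior vertex. There are also $I$ cycles with no special vertex.

Let $k$ special vertices lie outside $A$, and write $\Delta$ for the increase from $A$ to $B$. Then $\Delta x=T-k$ and $2T\ge3k$, so $T\le3\Delta x$. Joining $p$ components of $A$ into one raises the excess by at least $p-1$, so $\Delta\operatorname{comp}\ge I-\Delta x$. Thus $\Delta\psi\ge(T+I)/3>0$.

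By the maximality of $A_i$, every core $B\supsetneq A_i$ with at most $N$ edges therefore satisfies
$$g_i(B)-g_i(A_i)\ge L\max\{1,(T+I)/3\}.\tag{5}$$

*Choice of $X_i$.* We construct a set $X_i\subseteq A_i$ of good edges that meets every cycle of $A_i$, with pairwise distances in $A_i$ greater than $2\ell$.

Each component $J$ of $A_0$ has $\phi_0(J)\ge0$. By (S5) and (S6), this forces $e(J)\le3L$ and then $x(J)=0$. So $A_0$ is a disjoint union of cycles. Let $X_0$ consist of one good edge from each.

For $i\ge1$, we show by induction on $e(B)$ that $X_{i-1}$ extends to such a set for every core $B$ between $A_{i-1}$ and $A_i$. If $B\ne A_{i-1}$, then (5) gives a thread with at least $L/3$ good edges. Delete this thread and let $B^-\supseteq A_{i-1}$ be the largest core that remains. Apply the induction hypothesis to $B^-$. Then add a good edge of the thread at distance greater than $2\ell$ from its ends, if it has any.

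Every cycle of $B$ either contains the thread or lies in $B^-$. Every path of length at most $2\ell$ in $B$ between two vertices of $B^-$ lies in $B^-$. This completes the induction.

*Conclusion.* Part 1 follows from (4). By (5), a path of length at most $2\ell$ in $\Gamma$ between two vertices of $A_i$ lies in $A_i$. This gives part 2.

A cycle of $\Gamma-X_i$ is not contained in $A_i$. If it has at most $N/2$ edges, apply (5) to its union with $A_i$. Otherwise, by (S6), it has at least $N/4-|Y_i|\ge L$ good edges outside $Y_i$. ∎

## 4. Proof of Theorem 3

We assume (A3) here. The assertion about regular graphs is proved in Section 5.

### Step 1: batch 1 gives a 2-factor

The marks can be coupled so that whp they lie among the edges deleted in $G_{5\varepsilon}$. Let $c_1=\inf_n(\gamma n/2M)^2>0$. By (A3) and Markov's inequality, $\operatorname{def}(G-R)\le c_1t/2$ with probability $1-o_\varepsilon(1)$.

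Start with $H=G-R$ and a maximum 2-matching $F$, and reveal batch 1 one option at a time. Improve $F$ whenever possible, and perform each valid option that is a booster. Abort if $H$ is not admissible, or if more than $\sqrt\varepsilon\,n$ free edges of $G$ are not clear. By Lemma 7 and (S3), we never abort on $\mathcal S$.

Apply Lemma 8, taking $Z$ to consist of the non-clear free edges, the edges used or created by revealed options, and the edges at vertices of degree two. As long as $|F|<n$ and we have not aborted, the next option is a valid booster with probability at least $c_1$.

So with probability $1-o_\varepsilon(1)$ we obtain a 2-factor $F_0$ of a graph $H_0$, where $H_0$ is a version minus $R$. On $\mathcal S$, property (S4) applied to traces shows that $F_0$ has $O(n/\log n)$ cycles.

Let $E_0$ be the set of edges of $F_0$ that are clear edges of $G$ outside batch 1. There are at least $n/K$ blocks, so $F_0$ has at least $n/K$ edges outside $\Lambda$. Thus $|E_0|\ge n/(2K)$.

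### Step 2: batch 2 repairs and links all nearby 2-matchings

Condition on $G$, the marks and batch 1. Assume the bounds just obtained, including the bound on non-clear edges. Call an edge set *near* $H_0$, or *near* $F_0$, if it differs from that graph in at most $n/\log^2n$ edges. There are $e^{O(n/\log n)}$ such sets.

An option *links* two cycles of a 2-factor if it is valid and has one edge on each. Performing it merges the two cycles. We claim that whp batch 2 has the following two properties.

- **(B1)** Let $H$ be admissible and near $H_0$. Let $F\subseteq H$ be a 2-matching near $F_0$ with $|F|<n$. Then either $F$ has an improvement in $H$, or batch 2 contains a valid booster.
- **(B2)** Let $F$ be any 2-regular graph on $[n]$ near $F_0$. Group its cycles into the classes connected by links from batch 2. Then one class contains all but $n/\sqrt{\log n}$ of the good edges of $F\cap F_0$.

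For (B1), fix $H$ and $F$ and use Lemma 8 as in Step 1. Each option is a valid booster with conditional probability at least $c$. The probability of failure is at most $e^{-ct}$, which allows a union bound.

For (B2), fix $F$ and reveal the options in turn. At least $n/(4K)$ edges of $E_0\cap F$ are always unrevealed. As long as every class misses at least $n/\sqrt{\log n}$ of them, the next option joins two classes with probability at least $c/\sqrt{\log n}$. There can be only $O(n/\log n)$ such joins. So the probability of failure is at most $\exp(-ct/\sqrt{\log n})$, which again allows a union bound.

### Step 3: making every cycle meet batch 3

Condition also on batch 2, and assume $\mathcal S$, (B1) and (B2). Let $E_1$ be the set of good edges of $F_0$, so that $|E_1|\ge n/(3K)$. Write batch 3 as $(e_i,f_i)_{i\le t}$. Call a good edge *live* if it equals $e_i$ for some $i$ with $f_i\in E_1$.

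There is $a=a(K,\varepsilon)>0$ such that every fixed set $Y$ of at most $an$ good edges satisfies
$$\mathbb P(Y\text{ has fewer than }a|Y|\text{ live edges})\le e^{-a|Y|}.\tag{6}$$
To see this, take an unrevealed edge of $Y$. Reveal its position in batch 3, if it has one, and its partner. This can be repeated at least $|Y|/2$ times. Each time, the edge is live with conditional probability at least $c\varepsilon$. Chernoff's bound gives (6).

We now fix $\theta=\min\{ac_0/8,1/10\}$. This depends only on $K$ and $\varepsilon$, so it can be used in the definition of $\mathcal S$.

Call a cycle *dead* if it has fewer than $aL$ live edges. By (S4) and (S6), all but $\sqrt n$ cycles of $F_0$ have at least $\frac12c_0\log n$ good edges. By (6), each of these is dead with probability at most $n^{-4\theta}$. So whp $F_0$ has at most $n^{1-3\theta}$ dead cycles. Assume this, and start a list with these cycles.

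Put $b=\lceil n^{1-2\theta}/L\rceil$. Starting from $H_0$, $F_0$ and $Y_0=\emptyset$, do the following for $i=0,\dots,b-1$. All unspecified choices follow fixed rules that do not look at batch 3.

1. Delete the set $X_i$ of Lemma 9 from the current $H$ and $F$. Use (B1) repeatedly until $F$ is again a 2-factor. Append to the list the cycles of $F$ that were not in the previous 2-factor.
2. If $F$ has no dead cycle, stop.
3. Otherwise take the first entry of the list that is dead and has been a cycle of every 2-factor since it was listed. Form $Y_{i+1}$ by adding to $Y_i$ exactly $L$ good edges of this cycle that lie outside $Y_i$.

The procedure is well defined. The $L$ edges exist by Lemma 9(3), applied to the trace of the cycle. All the graphs $H$ are admissible by Lemmas 7 and 9. At most $4bL$ edges are ever deleted, and each costs at most one improvement. So $H$ and $F$ undergo $O(bL\log n)$ changes in total and stay near $H_0$ and $F_0$. For the same reason, the list has at most $b\log^2n$ entries.

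We claim that whp the procedure stops at instruction 2. If it does not, then $Y_b$ has $bL$ edges, of which fewer than $abL$ are live. But $Y_b$ is determined by the initial list and by the list positions chosen in instruction 3, and these positions are nondecreasing. So $Y_b$ belongs to a family that does not depend on batch 3 and has size at most
$$\exp\big(O(n^{1-3\theta}\log n)\big)\binom{\lceil b\log^2n\rceil+b}{b}=e^{o(bL)}.$$
By (6), the probability of not stopping is at most $e^{-abL+o(bL)}=o(1)$.

### Step 4: merging

We now have a 2-factor $F$ near $F_0$ with at least $aL$ live edges on each cycle. Let $\mathcal K$ be the class given by (B2). It contains all but $2n/\sqrt{\log n}$ edges of $E_1$.

Condition on all the $e_i$, on the set $I=\{i:f_i\in E_1\}$, and on $(f_i)_{i\notin I}$. This determines the live edges, and hence $F$ and $\mathcal K$. The edges $(f_i)_{i\in I}$ form a uniform sample without replacement from $E_1\setminus\{e_1,\dots,e_t\}$. This set has size at least $n/(4K)$.

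A given cycle outside $\mathcal K$ therefore has no link to $\mathcal K$ with probability at most
$$\big(C/\sqrt{\log n}\big)^{aL}=o(1/n).$$
So whp the links connect all the cycles of $F$. Distinct options share no edge. Performing the links of a spanning tree thus turns $F$ into a Hamilton cycle.

Hence $\pi(3t,r)=1-o_\varepsilon(1)$. Lemma 5, with $\varepsilon\to0$, completes the proof. ∎

## 5. The 2-matching condition and the proof of Theorem 2

We use the following case of Salez's theorem [18, Theorem 1]. Suppose that a sequence of graphs with $O(n)$ edges converges locally to the unimodular Galton–Watson tree with degree law $D$. Put $f=h'/\mu$ and $g(s)=\mathbb P(\mathrm{Bin}(D,s)\le2)$. Then the maximum size of a 2-matching, divided by $n$, converges to
$$\min_{s\in[0,1]}\Big\{2-g(s)-g(f(s))+\frac\mu2f(s)f(f(s))\Big\},\tag{7}$$
and every minimizer satisfies $f(f(s))=s$.

The function $h$ is concave, and $h(s)-sh'(s)=2(1-g(s))$. So at any solution of $f(f(s))=s$, the expression in (7) equals $\Phi(s)/2$.

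Now let $D\ge3$ have a finite third moment. Then $f$ is a decreasing bijection of $[0,1]$, and $\Phi(0)=\Phi(1)=2$. On $(0,1)$ we have $\Phi'(s)=\mu(f(s)-f^{-1}(s))$. Hence the critical points of $\Phi$ there are the fixed points of $f\circ f$.

**Lemma 10.** Suppose that $G$ has $O(n)$ edges and converges locally in probability to this tree. If $\Phi>2$ on $(0,1)$, then (A3) holds.

*Proof.* The limit of $G_q$ has degree law $\mathrm{Bin}(D,1-q)$. Apply (7) to it and rescale $s$ and $t$. It is enough to show that, for small $q$ and every $s\in[0,1-q]$,
$$\max_{t\in[0,1-q]}\Psi_q(s,t)\ge2-6q^2,\quad\text{where }\ \Psi_q(s,t)=h(s)+h(t)-\frac{\mu st}{1-q}.$$
We have $h(s)\ge\mu s-Cs^3$ and $h(1-u)\ge2-3u^2$. Therefore
$$\Psi_q(s,1-q-s^{3/2})\ge2-6q^2+\mu s^{5/2}-Cs^3.\tag{8}$$
This handles $s\le s_0$ for a constant $s_0>0$. By the symmetry of $\Psi_q$, it also handles $s\ge1-q-s_0^{3/2}$. The remaining values of $s$ lie in a fixed compact subset of $(0,1)$. There the maximum is $\Phi(s)-O(q)>2$. ∎

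**Lemma 11.** We have $\Phi>2$ on $(0,1)$ in each of the following cases: $D$ is a constant $d\ge3$; $D$ is a Poisson variable conditioned to be at least $k\ge3$; or $3\le D\le7$.

*Proof.* We have
$$-h''(s)=s\,\mathbb E\big[D(D-1)(D-2)(1-s)^{D-3}\big].$$
In the first two cases the expectation is log-concave in $s$. For Poisson parameter $\nu$, this holds because it is proportional to $e^y\,\mathbb P(\mathrm{Poi}(y)\ge k-3)$ with $y=\nu(1-s)$, and Gamma distribution functions are log-concave.

So the Schwarzian derivative $(\log|f'|)''-\frac12((\log|f'|)')^2$ is negative on $(0,1)$. This property is preserved by composition. For $f\circ f$, it says that $((f\circ f)')^{-1/2}$ is strictly convex. By Rolle's theorem, $f\circ f$ has at most one fixed point besides $0$ and $1$. Hence $\Phi$ has at most one critical point in $(0,1)$.

By (8) with $q=0$, we have $\Phi>2$ near both ends of $(0,1)$. If $\Phi\le2$ at an interior point, then $\Phi$ would have two interior local maxima, which is impossible.

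In the third case, put $w=s(1-s)\le1/4$. For $D=3,4,5,6,7$, the quantity $h(s)+h(1-s)-\mu w-2$ equals, respectively,
$$0,\qquad4w^2,\qquad5w^2,\qquad w^2(6-8w),\qquad7w^2(1-3w).$$
This quantity is linear in the law of $D$. So it is positive unless $D\equiv3$, which is covered by the first case. ∎

If $G$ is $d$-regular and satisfies (A1) and (A2), then Lemma 4 shows that it converges locally to the $d$-regular tree. Lemmas 10 and 11 then give (A3). This proves the last assertion of Theorem 3.

**Proof of Theorem 2.** A uniform graph with given degrees satisfies (A2) with $\Lambda$ empty. In the setting of part 4, it is standard that the graph converges locally in probability to the Galton–Watson tree. So Theorem 3 and Lemma 10 give the first half of part 4.

If $\Phi$ takes a value below $2$, then its minimum is attained at a critical point. Hence (7) is less than $1$, which gives the second half. Part 3 follows from part 4 and Lemma 11 by passing to subsequences.

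For part 1, pass to a subsequence along which $m/n$ converges, and condition on the degree sequence. We use its standard description (see [23]). Take i.i.d. Poisson variables conditioned to be at least $k$, with the parameter chosen so that their mean is $2m/n$. Condition on their sum being $2m$, an event of probability $\Omega(n^{-1/2})$. Then reweight by the probability that the configuration model is simple, which is bounded below when $\sum d_v^2=O(n)$.

By Chebyshev's inequality, whp $\sum e^{d_v}=O(n)$ and the degree distribution converges to a truncated Poisson law or to the constant $k$. Part 4 and Lemma 11 apply.

For part 2, the $k$-core of $G_{n,m}$ is whp empty or of linear size, because small sets are sparse. Given its vertex set and its number of edges, it is uniform among graphs of minimum degree at least $k$. Part 1 applies. ∎

## 6. Proof of Theorem 1

We take $\Lambda$ to be the set of the last $\lfloor\beta n\rfloor$ edges of the process, for a small $\beta>0$. Fix $\xi>0$. In this section $C$ and $c$ may depend on $d$ and $\xi$.

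Call a vertex *unsaturated* if its degree is less than $d$. Before step $i$, let $U_i$ be the number of unsaturated vertices and $A_i\ge1$ the number of available pairs. With $m=dn/2$,
$$U_i\ge\frac{2(m-i+1)}d,\qquad A_i\ge\max\Big\{1,\frac{U_i(U_i-d)}2\Big\}\ge\frac{U_i^2}{4d^2}.\tag{9}$$

### Verifying (A2)

Whp the process lasts $m$ steps [4]. Condition on this event and on the sequence of its last $\lfloor\beta n\rfloor$ edges. The probability of a final graph is then proportional to the sum of $\prod_iA_i^{-1}$ over all orderings of its free edges.

As in [21], we switch two free edges within an ordering, keeping their positions. Before the last $\lfloor\beta n\rfloor$ steps, each $A_i$ has order $n^2$ and changes by $O(n)$. During the last $\lfloor\beta n\rfloor$ steps the degrees are unchanged, so each $A_i$ changes by at most two. By (9), $\sum_i1/A_i=O(1)$. The product therefore changes by a factor bounded in terms of $d$ and $\beta$. This is (A2).

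It remains to find $\beta$ and $K$ such that, with probability at least $1-\xi-o(1)$, the graph $\Lambda$ is a forest satisfying (A1)(b). Theorem 3 holds for every sequence of such conditionings, and hence uniformly over them. Since $\xi$ is arbitrary, Theorem 1 will follow.

### A clock

Put $\Delta_i=U_i/A_i$ and $\tau_i=\sum_{j<i}\Delta_j$. By (9), for all $k\ge1$,
$$\sum_i\Delta_i^2\le C,\qquad\tau_i\le C\log n,\qquad\sum_i\frac{\min(k,U_i)^2}{A_i}\le Ck.\tag{10}$$
Let $\varphi_j(s)=(1+s)^{d-j}e^{-s}$. We claim that, for a suitable $c$, the event
$$\mathcal E=\{U_i\ge cn\varphi_1(\tau_i)\text{ at every step }i\}$$
has probability at least $1-\xi/2$.

We use a balls-in-bins construction, as in [22]. Give each vertex an independent Poisson clock of rate one. Wait for two rings at unsaturated vertices. Add the corresponding pair if it is available, and otherwise discard both rings. Repeating this generates the $d$-process.

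Given the sequence of edges, the durations of the steps are independent, with means $\Delta_i$ and variances $O(\Delta_i^2)$. By Kolmogorov's inequality, with probability at least $1-\xi/4$ every step $i$ starts by time $\tau_i+C$.

A vertex with at most $d-1$ rings by time $s$ is still unsaturated. The number of such vertices is binomial, with mean of order $n\varphi_1(s)$. Apply Chebyshev's inequality at all integers $s$ for which this mean exceeds a large constant. With probability at least $1-\xi/4$, all these numbers are at least half their means. For the remaining $s$, use $U_i\ge2$. This proves the claim.

### Subgraph probabilities

Let $T\ge d$ be a large integer. Call an edge *late* if it is added at a step with $\tau_i\ge T$. On $\mathcal E$, linearly many vertices are unsaturated at the first such step. So for a small $\beta=\beta(T,\xi,d)$, all edges of $\Lambda$ are late. It suffices to study the graph of late edges.

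**Lemma 12.** Let $J$ be a graph on $k$ given vertices, with all degrees in $[1,d]$. Give each edge $e$ an integer $s_e\ge T$, and put $s_v=\max_{e\ni v}s_e$. The probability that $\mathcal E$ holds and that each $e\in J$ is added at a step with $\lfloor\tau_i\rfloor=s_e$ is at most
$$C^k\,\frac{\prod_v\varphi_{\deg_J(v)}(s_v)}{\prod_e n\varphi_1(s_e)}.$$
The constant $C$ does not depend on $T$.

*Proof.* Let $V_i=\{v\in V(J):\tau_i<s_v\}$. Give each pair $e$ that is available at step $i$ a weight $\rho_i(e)$, as follows.

- If $e\in J$ and $\lfloor\tau_i\rfloor=s_e$, the weight is $n\varphi_1(s_e)$.
- Any other $e\in J$ has weight $1$.
- If $e\notin J$, the weight is $\prod_{v\in e\cap V_i}s_v^{-1}$.

Let $\bar\rho_i$ be the average weight, and let $e_i$ be the pair chosen. The weights are determined by the past, so $\prod_i\rho_i(e_i)/\bar\rho_i$ has mean one.

On the event in question,
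$$\prod_i\rho_i(e_i)\ge\prod_en\varphi_1(s_e)\prod_vs_v^{-(d-\deg_Jv)}.$$
On this event every vertex of $V_i$ is unsaturated, so $|V_i|\le\min(k,U_i)$. Each such vertex lies in at least $U_i-|V_i|-2d$ available pairs outside $J$ whose other end is outside $V_i$. Hence
$$\bar\rho_i-1\le C\Delta_i\,\big|\{e:s_e=\lfloor\tau_i\rfloor\}\big|-\Delta_i\sum_{v\in V_i}\Big(1-\frac1{s_v}\Big)+\frac{C|V_i|^2}{A_i}.$$
Here we used $\mathcal E$ for the first term. Summing with (10) gives $\prod_i\bar\rho_i\le\exp(Ck-\sum_vs_v)$. Markov's inequality finishes the proof. ∎

### Late cycles

For $s,s'\ge T$,
$$\frac{\varphi_2(\max(s,s'))}{\sqrt{\varphi_1(s)\varphi_1(s')}}\le\frac{Ce^{-|s-s'|/4}}{\max(s,s')}.$$
Sum Lemma 12 over cycles according to their length $k$ and their smallest label $s$. The expected number of late cycles on $\mathcal E$ is at most
$$\sum_{k\ge3}\sum_{s\ge T}(C/s)^k=O(T^{-2}).$$
This is less than $\xi/4$ for large $T$.

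### Late trees

Root a tree with $k$ vertices at a leaf whose edge has label $s$. For every other vertex $v$, let $s'_v$ be the label of the edge to its parent. Summed over the at most $n^k$ copies of the tree, Lemma 12 gives
$$nC^k\varphi_1(s)\prod_{v\ne\text{root}}\frac{\varphi_{\deg v}(s_v)}{\varphi_1(s'_v)}.\tag{11}$$
The factors at leaves and at vertices of degree at least three are at most one.

For vertices of degree two, let $p\ge1$ and $s\ge T\ge4p$. Then
$$\sum_{s'\ge T}\frac{\varphi_2(\max(s,s'))}{\varphi_1(s)}(s')^p\le\frac Cs\sum_{s'\ge T}e^{-(s'-s)_+/2}(s')^p\le\frac Cp\,s^p.\tag{12}$$
Choose $p$ so large that the factor $C/p$ in (12), multiplied by the constant in (11), is at most $1/2$. Then take $T\ge4p$.

For a path with $k$ vertices, repeated use of (12) bounds the sum of (11) over all labels by $O(n2^{-k})$. So the expected number of late paths on $\mathcal E$ is $O(n)$. When the late graph is a forest, its components satisfy
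$$\sum_B|B|^2=n+2\cdot\#\{\text{late paths}\}.$$
For large $K$, the probability that this exceeds $Kn$ on $\mathcal E$ is less than $\xi/4$.

Finally, fix an integer $j\ge2$. A tree with at most $j$ leaves consists of at most $2j$ paths whose interior vertices have degree two. The first label on each path has $O(\log n)$ possible values, by (10). Applying (12) along each path bounds the sum of (11) by $n2^{-k}(\log n)^{O_j(1)}$.

There are $k^{O_j(1)}$ such trees with $k$ vertices, up to isomorphism. Any $j$ vertices in one component of a forest span such a tree. Therefore, on the event that $\mathcal E$ holds and the late graph is a forest, $\sum_B|B|^j$ has expectation at most $n(\log n)^{O_j(1)}$.

On this event, Markov's inequality gives $\max|B|\le n^{2/j}$ except with probability $o(1)$. Letting $j$ grow sufficiently slowly gives $\max|B|=n^{o(1)}$. This verifies (A1)(b) and proves Theorem 1. ∎
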